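\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\sech}{sech}
\begin{document}
\title[Stability of line kinks for sine-Gordon]
{Asymptotic stability of line kinks for\\ the sine-Gordon equation in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the line kink of the sine-Gordon equation in the plane is
asymptotically stable under small, smooth, compactly supported perturbations.
No symmetry is assumed. The solution splits into a bent kink and a remainder
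that decays like $1/t$ in interior cones. The bend consists of two fronts which
run to $y=\pm\infty$ at the speed of light and leave behind a straight kink
with a constant shift. The proof uses a transformation of Miura type which
annihilates every bent kink and turns the problem into a Klein-Gordon equation
without potential.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}
The two-dimensional sine-Gordon equation
\begin{equation}\label{eq:SG}
\pd_t^2\phi-\pd_x^2\phi-\pd_y^2\phi+\sin\phi=0
\quad\text{for $t>0$ and $(x,y)\in\R^2$}
\end{equation}
governs the phase difference across a large Josephson junction. Together with
the $\phi^4$ model, it is the standard example of a scalar field with domain
walls. The function
$$K(x)=4\arctan e^x$$
is a static solution of \eqref{eq:SG}, which we call the line kink.

In one space dimension the stability of $K$ is well understood. Orbital
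stability is due to Henry, Perez and Wreszinski \cite{HPW}. Wobbling kinks
prevent asymptotic stability in the energy space (see \cite{AMP}). Asymptotic
stability in weighted spaces was proved by inverse scattering \cite{CLL}, by
the B\"acklund transformation \cite{KY}, and by perturbative methods in
\cite{LS} for odd data and in \cite{CL} for general data.

In the plane, inverse scattering is not available and the kink can bend.
Moreover, bends do not disperse, since $K(x-f(t\pm y))$ solves \eqref{eq:SG}
for every smooth $f$ (see \cite{VV}). We therefore write solutions as
\begin{equation}\label{eq:ansatz}
\phi(t,x,y)=K(x-h(t,y))+v(t,x,y)\,,
\end{equation}
where $h$ is the position of the crest. The question is whether $v$ decays and
whether $h$ settles down. As far as we know, this has been open in two space
dimensions. Our first theorem answers both parts.

\begin{theorem}\label{thm:stability}
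For every $R>0$ there are positive constants $\eps_0$ and $C$ with the
following property. Let $u_0,u_1\in C_0^\infty(\R^2)$ be supported in
$\{x^2+y^2\le R^2\}$, let
$$\eps:=\|u_0\|_{H^{12}}+\|u_1\|_{H^{11}}<\eps_0\,,$$
and let $\phi$ be the solution of \eqref{eq:SG} with
$(\phi,\phi_t)|_{t=0}=(K+u_0,u_1)$. Then there are a number $h_\infty$ and a
smooth function $h(t,y)$, vanishing for $|y|\ge t+R$, such that $h$ and the
remainder $v$ in \eqref{eq:ansatz} satisfy, for $t\ge0$,
\begin{align}
\label{T1}
&\sup_x|v(t,x,y)|\le C\eps\la t\ra^{-5/8}\la t-|y|\ra^{-3/8}\,,\qquad
\|v(t)\|_{L^2(\R^2)}\le C\eps\,,\\
\label{T2}
&|v_x|+|\phi_t|+|\phi_y|\le C\eps\la t\ra^{-1}\quad\text{for $|y|\le t/2$,}\\
\label{T3}
&|h(t,y)-h_\infty|\le C\eps\la t-|y|\ra^{-1/8}\quad\text{for $|y|\le t+R$,}\\
\label{T4}
&\Bigl|h_\infty+\frac18\int_{\R^2}u_1(x,y)\sech x\,dxdy\Bigr|\le C\eps^2\,.
\end{align}
\end{theorem}

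\begin{remark}
In particular, $(\phi,\phi_t)$ tends to the single static kink
$(K(\cdot-h_\infty),0)$ in $C^1\times C^0$ on compact sets. In each cone
$|y|\le ct$ with $c<1$, the bound \eqref{T1} gives the decay $1/t$ of free
Klein-Gordon waves in the plane. A kick sets a one-dimensional kink in motion,
whereas it only displaces the line kink by a finite amount.
\end{remark}

The shift $h_\infty$ occupies an interval of length about $2t$, so it is not
small in $L^2(\R^2)$.

\begin{theorem}\label{thm:instability}
Under the assumptions of Theorem~\ref{thm:stability},
$$\lim_{t\to\infty}t^{-1}\|\phi(t)-K\|_{L^2(\R^2)}^2
=2\|K(\cdot-h_\infty)-K\|_{L^2(\R)}^2\,.$$
If $\int u_1\sech x\,dxdy\neq0$, the limit is positive for the data
$(K,\lambda u_1)$ with any sufficiently small $\lambda\ne0$.
\end{theorem}

\begin{remark}
Every other translated, rotated or boosted kink is at infinite
$L^2(\R^2)$-distance from $\phi(t)$. Hence the family of straight kinks is
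orbitally unstable in $L^2(\R^2)$.
\end{remark}

The third theorem says that the crest becomes a free wave on the line, and that
the radiation, measured by
\begin{equation}\label{eq:w}
w=\phi_x-2\sin\frac\phi2\,,
\end{equation}
becomes a free wave in the plane.

\begin{theorem}\label{thm:scattering}
Under the assumptions of Theorem~\ref{thm:stability}, there are functions
$f_\pm$ on $\R$ with $f_\pm(s)=0$ for $s\le-R$ and
$|f_\pm(s)-h_\infty|\le C\eps\la s\ra^{-1/8}$ for $s\ge0$, and a finite energy
solution $w_\infty$ of $(\pd_t^2-\pd_x^2-\pd_y^2+1)w_\infty=0$, such that for
$t\ge0$,
\begin{gather*}
\sup_y|h(t,y)-f_+(t-y)-f_-(t+y)+h_\infty|\le C\eps\la t\ra^{-1/8}\,,\\
\|(w-w_\infty)(t)\|_{H^1(\R^2)}+\|\pd_t(w-w_\infty)(t)\|_{L^2(\R^2)}
\le C\eps^2\la t\ra^{-1/8}\,.
\end{gather*}
\end{theorem}

We have not tried to optimize the regularity or the exponent $1/8$.

We next compare these theorems with earlier work on planar waves. For
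reaction-diffusion fronts, the displacement of the front decays by diffusion
(Xin \cite{Xin}, Kapitula \cite{Kap}). For semilinear wave equations, Jerrard
\cite{Jer} showed that thin walls follow timelike minimal surfaces on finite
time intervals. The closest result to ours is that of Cuccagna \cite{Cu}, who
proved asymptotic stability of the $\phi^4$ kink in \emph{three} space
dimensions for compactly supported perturbations. There the crest solves a wave
equation in two variables and decays. With one transverse variable it does not
decay, and there is a second obstacle. The linearized operator has a threshold
resonance, so $v$ decays only like $1/t$ even near the kink. The force exerted
on the crest is then of size $t^{-2}$ on an interval of length $2t$, which
would in general produce a logarithmic drift.

The method comes from Mizumachi's work \cite{Miz} on line solitons of the KP-II
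equation, where there is also just one transverse variable (see \cite{MT,Miz2,Pom}
for related results). He conjugates the linearized flow to the free one by
linearized Miura transformations. The modes lost in the conjugation are
identified with modulations of the crest, which obey a one-dimensional wave
system. Theorem~\ref{thm:instability} is the counterpart of his instability
theorem.

In our problem the role of the Miura transformation is played by the Bogomolny
expression \eqref{eq:w} (see \cite{Bog}). Its linearization is the Darboux
operator used for one-dimensional kinks in \cite{KMMV,LS}. We apply the
transformation at the nonlinear level, as has been done for harmonic map
solitons (see \cite{GKT,RS}). Since $w$ vanishes on every bent kink
$K(x-h(t,y))$, it solves a semilinear equation with constant linear part, and no
moving frame is needed. We analyze this equation in hyperbolic coordinates in
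$(t,y)$, following \cite{Kla,Del}, and combine this with dispersion in $x$, as in
\cite{Cu}. The logarithmic drift is excluded by a cancellation: near the kink,
$v$ is to leading order a multiple of the odd resonance $\tanh(x-h)$, which
exerts no force on the crest. The argument does not cover the $\phi^4$ model
in the plane, whose kink has an internal mode.

The paper is organized as follows. Section~\ref{sec:miura} introduces the
transformation, and Section~\ref{sec:prelim} collects standard estimates. We
fix the decomposition \eqref{eq:ansatz} in Section~\ref{sec:decomp} and derive
the equations for the crest in Section~\ref{sec:modulation}. Assuming pointwise
decay, we bound high derivatives in Section~\ref{sec:energy}. We recover the
decay of $w$ in Section~\ref{sec:dispersive} and the bounds on $h$ in
Section~\ref{sec:crest}. The theorems are proved in
Sections~\ref{sec:thm1}--\ref{sec:thm3}.

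As for notation, $\la x\ra=\sqrt{1+x^2}$, $D=-i\pd_x$, and
$$\Box_0=\pd_t^2-\pd_y^2\,,\qquad Q(f,g)=f_tg_t-f_yg_y\,.$$
We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ with $C$ depending only on $R$.
We put $K_h^{(j)}=K^{(j)}(x-h)$, and we often use
$$K'=2\sech x=2\sin\frac K2\,,\quad \cos\frac K2=-\tanh x\,,\quad
K''=\sin K\,,\quad\int_\R (K')^2dx=8\,.$$

\section{The Bogomolny transformation and the zero mode}
\label{sec:miura}
In this section we derive the equation for $w$ and show how to invert the
linearized transformation.

\begin{lemma}\label{lem:transform}
If $\phi$ is a smooth solution of \eqref{eq:SG}, then \eqref{eq:w} satisfies
\begin{equation}\label{eq:KG}
\Box_0w-w_{xx}+w=N:=\frac12\sin\frac\phi2\,\bigl(Q(\phi,\phi)-w^2\bigr)\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $B=2\sin(\phi/2)$, and let $B'$, $B''$ be its derivatives in $\phi$. Then
$BB'=\sin\phi$ and $\phi_x=w+B$, so
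$\Box_0\phi=\phi_{xx}-BB'=w_x+B'w$. Hence
\begin{align*}
\Box_0w&=(\pd_x-B')(w_x+B'w)-B''Q(\phi,\phi)\\
&=w_{xx}+\bigl(BB''-(B')^2\bigr)w+B''\bigl(w^2-Q(\phi,\phi)\bigr)\,.
\end{align*}
Finally, $B''=-\frac12\sin(\phi/2)$ and $BB''-(B')^2=-1$.
\end{proof}

The linearization of \eqref{eq:w} at $K$ is $A=\pd_x+\tanh x$. It satisfies
$$A^*A=-\pd_x^2+\cos K\,,\qquad AA^*=-\pd_x^2+1\,,\qquad AK'=0\,,\qquad
A\tanh x=1\,.$$
Thus $A$ conjugates the linearized flow to the free one. It loses the zero mode
$K'$, and it sends the threshold resonance $\tanh x$ to a constant. The zero
mode is the only information lost.

\begin{lemma}\label{lem:inverse}
Let $f$ be smooth and bounded, and let $g=Af$. For $k=0$ and $k=2$,
\begin{equation}\label{eq:inv1}
\sup_x\la x\ra^{-k}|f(x)|\lesssim\sup_x\la x\ra^{-k}|g(x)|
+\Bigl|\int fK'dx\Bigr|\,.
\end{equation}
If $f$ also depends on a parameter $\theta\in\R$ and $f\in H^8(\R^2)$, then
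\begin{equation}\label{eq:inv2}
\|f\|_{H^8(\R^2)}\lesssim\|g\|_{H^8(\R^2)}+\Bigl\|\int fK'dx\Bigr\|_{H^8(\R)}\,.
\end{equation}
\end{lemma}
\begin{proof}
Solving the ordinary differential equation, we find
$$f=Ig+\frac{\sech x}{4}\int(f-Ig)K'dx\,,\qquad
Ig(x)=\int_0^x\frac{\cosh x'}{\cosh x}\,g(x')\,dx'\,.$$
The kernel of $I$ is at most $2e^{-|x-x'|}$ in absolute value. This gives
\eqref{eq:inv1}, and also the $L^2$ bounds for $\pd_\theta^jf$, because
$\pd_\theta$ commutes with $I$. Derivatives in $x$ are estimated inductively from
$f_x=g-f\tanh x$.
\end{proof}

\section{Preliminaries}
\label{sec:prelim}
\subsection{Hyperbolic coordinates}
Since the nonlinearity is globally Lipschitz, $\phi$ exists for all time and is
smooth. From now on we translate time so that the data are given at
$t=t_0:=R+1$. By finite speed of propagation, $u=\phi-K$ and $w$ are supported
in $\{\sqrt{x^2+y^2}\le t-1\}$. For $|y|<t$, let
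$$t=\tau\cosh\theta\,,\quad y=\tau\sinh\theta\,,\quad \sigma=\log\tau\,,\quad
\ell_\pm=\sigma\pm\theta=\log(t\pm y)\,.$$
On the support of $u$ we have
\begin{equation}\label{eq:support}
e^{|\theta|}\le\tau\,,\qquad \ell_\pm\ge0\,,\qquad |x|\le\tau\,.
\end{equation}
In these variables,
$$\Box_0=\pd_\tau^2+\tau^{-1}\pd_\tau-\tau^{-2}\pd_\theta^2
=\tau^{-2}(\pd_\sigma^2-\pd_\theta^2)\,,\qquad
Q(f,g)=f_\tau g_\tau-\tau^{-2}f_\theta g_\theta\,.$$
We set
$$P=\phi_\tau\,,\qquad S=\tau^{-1}\phi_\theta\,,\qquad \Psi=\tau^{1/2}w\,.$$
Then $Q(\phi,\phi)=P^2-S^2$, and \eqref{eq:KG} becomes
\begin{equation}\label{eq:Psi}
\Psi_{\tau\tau}-\Psi_{xx}+\Psi
=F:=\tau^{-2}\Bigl(\Psi_{\theta\theta}-\frac14\Psi\Bigr)+\tau^{1/2}N\,.
\end{equation}

Let $\tau_0=t_0$. The region $\tau\ge\tau_0$ lies in $t\ge t_0$. The part of the
support where $\tau\le\tau_0$ lies in $t\le\tau_0^2$. Standard energy estimates
on this bounded time interval and the Sobolev embedding give, for small $\eps$,
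\begin{equation}\label{eq:local}
\|u\|_{C^{10}([t_0,\tau_0^2]\times\R^2)}\lesssim\eps\,.
\end{equation}

\subsection{Product and dispersive estimates}
At fixed $\tau$, we denote by $\|\cdot\|_*$ the $H^8$ norm and by
$\|\cdot\|_\infty$ the supremum norm. They are taken in $(x,\theta)\in\R^2$, or in
$\theta\in\R$ for functions independent of $x$. We use the Moser inequalities
(see \cite[Chapter~13, \S3]{Tay})
\begin{gather}
\label{eq:moser1}
\|fg\|_*\lesssim\|f\|_\infty\|g\|_*+\|g\|_\infty\|f\|_*\,,\\
\label{eq:moser2}
\|\Phi(x,f)\|_*\lesssim\|\Phi\|_{C^9(\R\times[-1,1])}\|f\|_*
\quad\text{if $\Phi(x,0)=0$ and $\|f\|_\infty\le1$.}
\end{gather}
For functions of $\theta$ alone, \eqref{eq:moser2} is used with $x$ as a fixed
parameter and with the $C^9$ norm of $\Phi(x,\cdot)$.

We also need two estimates for $U(s)=e^{is\la D\ra}$ on the line. Improved local
decay of the type \eqref{eq:disp2} is familiar from the one-dimensional theory
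(see \cite{LS}).

\begin{lemma}\label{lem:disp}
Let $a(\xi)$ be one of $1$, $\la\xi\ra^{-1}$ and $\xi\la\xi\ra^{-1}$. Then
\begin{gather}
\label{eq:disp1}
\|a(D)U(s)f\|_{L^\infty(\R)}\lesssim\la s\ra^{-1/2}\|f\|_{W^{2,1}(\R)}\,,\\
\label{eq:disp2}
\bigl|D\la D\ra^{-1}U(s)f(x)\bigr|\lesssim\la x\ra|s|^{-3/2}
\bigl(\|f\|_{W^{2,1}(\R)}+\|xf\|_{W^{2,1}(\R)}\bigr)\,.
\end{gather}
\end{lemma}
\begin{proof}
For \eqref{eq:disp1} it suffices to bound
$\int e^{i(x\xi+s\la\xi\ra)}a(\xi)\la\xi\ra^{-2}d\xi$ by $C\la s\ra^{-1/2}$.
The integral converges absolutely. By van der Corput's lemma, the region
$\la\xi\ra\simeq2^j$ contributes
$O((|s|2^{-3j})^{-1/2}2^{-2j})=O(|s|^{-1/2}2^{-j/2})$, which is summable in $j\ge0$.

Since $\pd_\xi e^{is\la\xi\ra}=is\xi\la\xi\ra^{-1}e^{is\la\xi\ra}$, we have
$$sD\la D\ra^{-1}U(s)f=U(s)(xf)-xU(s)f\,.$$
So \eqref{eq:disp2} follows from \eqref{eq:disp1}.
\end{proof}

\section{Decomposition of the perturbed line kink}
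\label{sec:decomp}
We fix $h$ in \eqref{eq:ansatz} by requiring
\begin{equation}\label{eq:orth}
\int_\R v(t,x,y)K'(x-h(t,y))\,dx=0\,.
\end{equation}
The map $(h,u)\mapsto\int(u+K-K_h)K_h'\,dx$ is smooth on $\R\times L^\infty(\R)$.
It vanishes at the origin, where its derivative in $h$ equals $8$. By the
implicit function theorem, there is a smooth function $\mathfrak h$ on a ball
around $0$ in $L^\infty(\R)$ such that $h=\mathfrak h(u(t,\cdot,y))$ satisfies
\eqref{eq:orth}, and
$$\mathfrak h(0)=0\,,\qquad \mathfrak h'(0)u=-\frac18\int uK'dx\,.$$
This defines a smooth $h$ wherever $\sup_x|u|$ is small. Both $h$ and $v$ vanish
for $|y|\ge t-1$. For $|x|\ge\tau$ we have $v=K-K_h$.

We will compare $h$ with the solution $h^0$ of
$$\Box_0h^0=0\,,\qquad (h^0,h^0_t)|_{t=t_0}=-\frac18\int(u_0,u_1)K'dx\,.$$
It is the sum of a function of $t-y$ and a function of $t+y$, whose derivatives
are supported in $[1,2R+1]$. It vanishes for $|y|\ge t-1$, and by d'Alembert's
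formula
\begin{gather}
\label{eq:h0a}
|h^0|\lesssim\eps\,,\qquad|\pd_{\ell_\pm}h^0|\lesssim\eps e^{-\ell_\pm/8}\,,\\
\label{eq:h0b}
h^0=-\frac18\int_{\R^2}u_1\sech x\,dxdy\quad\text{if $t-|y|\ge2R+1$.}
\end{gather}

\begin{lemma}\label{lem:initial}
If $\eps$ is small, then $h$ is defined on $[t_0,\tau_0^2]\times\R$, and there
$\|h\|_{C^{10}}\lesssim\eps$ and $\|h-h^0\|_{C^1}\lesssim\eps^2$.
\end{lemma}
\begin{proof}
Let $h^1=-\frac18\int uK'dx$. By \eqref{eq:local} and the smoothness of
$\mathfrak h$, the first bound holds and $\|h-h^1\|_{C^1}\lesssim\eps^2$. Since
$\Box_0u=-A^*Au+O(u^2)$ and $AK'=0$, we have $\Box_0h^1=O(\eps^2)$. The functions
$h^1$ and $h^0$ have the same Cauchy data, so $\|h^1-h^0\|_{C^1}\lesssim\eps^2$.
\end{proof}

The bootstrap argument is based on the quantity
$$\bM(T)=\sup_{\tau_0\le\tau\le T}\Bigl\{\|h\|_\infty
+\tau\bigl(\|v\|_\infty+\|w\|_\infty+\|P\|_\infty+\|S\|_\infty\bigr)\Bigr\}\,.$$
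From here to the end of Section~\ref{sec:crest}, we take $\tau\in[\tau_0,T]$ and
assume that $h$ is defined for these $\tau$ and that
\begin{equation}\label{eq:B}
\bM(T)\le\mu\,,\qquad \eps\le\mu\le\mu_0\,.\tag{B}
\end{equation}
Here $\mu_0$ is a small constant depending only on $R$. Implicit constants are
independent of $T$, $\eps$ and $\mu$.

The components of $P$ and $S$ along the zero mode are
$$p=\int PK_h'\,dx\,,\qquad q=\int SK_h'\,dx\,.$$
Let $\eta=K_h-K$, so that $u=\eta+v$. Subtracting $K_h'=2\sin(K_h/2)$ from
\eqref{eq:w}, and differentiating \eqref{eq:w} in $\tau$ and $\theta$, we obtain
\begin{equation}\label{eq:elliptic}
Av=w+c_0v\,,\qquad AP=w_\tau+c_1P\,,\qquad AS=\tau^{-1}w_\theta+c_1S\,,
\end{equation}
where
$$c_0=\int_0^1\Bigl(\cos\frac{K+\eta+\lambda v}2-\cos\frac K2\Bigr)d\lambda\,,
\qquad c_1=\cos\frac{K+\eta+v}2-\cos\frac K2\,.$$
By \eqref{eq:B}, $\|c_0\|_\infty+\|c_1\|_\infty\lesssim\mu$.

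\begin{lemma}\label{lem:recover}
At each point $(\tau,\theta)$,
$$\sup_x|v|\lesssim\sup_x|w|\,,\qquad
\sup_x|P\pm S|\lesssim\sup_x|w_\tau\pm\tau^{-1}w_\theta|+|p\pm q|\,.$$
\end{lemma}
\begin{proof}
Apply \eqref{eq:inv1} with $k=0$ to $f=v$ and to $f=P\pm S$, using
\eqref{eq:elliptic} and \eqref{eq:orth}. The terms $c_jf$ and
$\int f(K'-K_h')\,dx$ are $O(\mu\sup_x|f|)$, so they can be absorbed.
\end{proof}

\section{Modulation equations}
\label{sec:modulation}
We give the equation for the crest in two forms. The first is suited to energy
estimates and the second to pointwise estimates. Let
\begin{gather*}
m=\int vK_h''\,dx\,,\qquad M=8-m\,,\\
\cR=\sin(K_h+v)-\sin K_h-v\cos K_h
=-v^2\int_0^1(1-\lambda)\sin(K_h+\lambda v)\,d\lambda\,.
\end{gather*}

\begin{lemma}\label{lem:modulation}
We have
\begin{equation}\label{eq:pq}
p=-Mh_\tau\,,\qquad q=-M\tau^{-1}h_\theta\,,
\end{equation}
and
\begin{equation}\label{eq:mod1}
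\begin{split}
p_\tau+\frac{p-q_\theta}\tau&=g_1:=-\int\cR K_h'\,dx-h_\tau\int PK_h''\,dx
+\frac{h_\theta}\tau\int SK_h''\,dx\,,\\
q_\tau+\frac{q-p_\theta}\tau&=g_2:=-h_\tau\int SK_h''\,dx
+\frac{h_\theta}\tau\int PK_h''\,dx\,.
\end{split}
\end{equation}
Moreover,
\begin{equation}\label{eq:mod2}
\pd_\sigma(M^2h_\sigma)-\pd_\theta(M^2h_\theta)=\tau^2MG\,,\qquad
G:=\int\cR K_h'\,dx+Q(h,h)\int vK_h'''\,dx\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\pd$ be $\pd_\tau$ or $\pd_\theta$. Then $\pd v=\pd\phi+K_h'\pd h$.
Differentiating \eqref{eq:orth} gives $\int K_h'\pd\phi\,dx=-M\pd h$, which is
\eqref{eq:pq}.

By \eqref{eq:SG}, $\Box_0\phi=v_{xx}-v\cos K_h-\cR$. Since $K'''=K'\cos K$, it
follows that $\int K_h'\Box_0\phi\,dx=-\int\cR K_h'\,dx$. Now \eqref{eq:mod1} is
obtained by integrating the identities
$$P_\tau+\frac{P-S_\theta}\tau=\Box_0\phi\,,\qquad
S_\tau+\frac{S-P_\theta}\tau=0$$
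against $K_h'$.

Because $\int K'K''dx=0$, we have
$\int K_h''\pd\phi\,dx=\pd m+\pd h\int vK_h'''\,dx$. Therefore
$g_1=-G-Q(h,m)=-G+Q(h,M)$. By \eqref{eq:pq}, the first equation of
\eqref{eq:mod1} then reads
$$\pd_\sigma(Mh_\sigma)-\pd_\theta(Mh_\theta)+M_\sigma h_\sigma-M_\theta h_\theta
=\tau^2G\,.$$
Multiplying by $M$, we get \eqref{eq:mod2}.
\end{proof}

By \eqref{eq:B} and \eqref{eq:pq},
\begin{equation}\label{eq:sup}
|m|+|p|+|q|+|h_\tau|+\tau^{-1}|h_\theta|\lesssim\mu\tau^{-1}\,.
\end{equation}

\section{Energy estimates}
\label{sec:energy}
In this section we show that high derivatives grow at most by a small power of
$\tau$, compared with the linear energy estimate.

\begin{lemma}\label{lem:energy}
If $\mu_0$ is small enough, then
$$\|w\|_*+\|w_\tau\|_*+\|P\|_*+\|S\|_*+\|m\|_*+\|h_\tau\|_*
+\tau^{-1}\|h_\theta\|_*\lesssim\eps\tau^{-2/5}\,.$$
\end{lemma}

The dependence of the coefficients on $h$ is handled by the following claim.

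\begin{claim}\label{cl:average}
We have $\|\eta\|_*\lesssim\|h\|_*$. For $j=1,2$ and $f\in H^8(\R^2)$,
\begin{gather*}
\Bigl\|\int(K_h^{(j)}-K^{(j)})f\,dx\Bigr\|_*\lesssim\mu\|f\|_*+\|f\|_\infty\|h\|_*\,,\\
\Bigl\|\int K_h^{(j)}f\,dx\Bigr\|_*\lesssim\|f\|_*+\|f\|_\infty\|h\|_*\,.
\end{gather*}
\end{claim}
\begin{proof}
Fix $x$ and $0\le j\le8$. As a function of $\theta$, the difference
$K^{(j)}(x-h)-K^{(j)}(x)$ is bounded by $C\mu e^{-|x|}$. By \eqref{eq:moser2}, its
$H^8$ norm is at most $Ce^{-|x|}\|h\|_*$. This proves the first assertion. For
the others, apply \eqref{eq:moser1} in $\theta$, and integrate in $x$ using the
Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Let
\begin{gather*}
E^2=\|\Psi_\tau\|_*^2+\|\Psi_x\|_*^2+\|\Psi\|_*^2+\tau^{-2}\|\Psi_\theta\|_*^2
+\tau\bigl(\|p\|_*^2+\|q\|_*^2\bigr)\,,\\
X=\tau^{-1/2}E+\mu\tau^{-1}\|h\|_*\,.
\end{gather*}
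All norms below are finite, since the functions are smooth, have compact support
in $\theta$, and decay exponentially in $x$. By \eqref{eq:local} and
Lemma~\ref{lem:initial}, $X(\tau_0)\lesssim\eps$. By definition,
$$\|w\|_*+\|w_\tau\|_*+\tau^{-1}\|w_\theta\|_*+\|p\|_*+\|q\|_*\lesssim X\,.$$

We first show that $X$ controls the remaining quantities. By \eqref{eq:moser2}
and Claim~\ref{cl:average}, $\|c_0\|_*+\|c_1\|_*\lesssim\|h\|_*+\|v\|_*$. Let $f$
be one of $v$, $P$, $S$. Then $\int fK_h'\,dx$ is $0$, $p$ or $q$, and
$\|f\|_\infty\le\mu/\tau$. Applying \eqref{eq:inv2} to \eqref{eq:elliptic}, and
using \eqref{eq:moser1} and Claim~\ref{cl:average}, we get
$$\|f\|_*\lesssim X+\mu\|f\|_*+\mu\tau^{-1}(\|h\|_*+\|v\|_*)\,.$$
Taking first $f=v$, and then $f=P$ and $f=S$, we find that $\|f\|_*\lesssim X$.
Claim~\ref{cl:average} gives the same bound for $m$, $\int PK_h''\,dx$ and
$\int SK_h''\,dx$. By \eqref{eq:pq} and the Moser inequalities, it also holds for
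$h_\tau$ and $\tau^{-1}h_\theta$. Together with \eqref{eq:B} and \eqref{eq:sup},
this shows that
\begin{equation}\label{eq:admissible}
\|f\|_*\lesssim X\,,\qquad\|f\|_\infty\lesssim\mu\tau^{-1}
\end{equation}
for each $f$ in the list
$$w\,,\quad v\,,\quad P\,,\quad S\,,\quad m\,,\quad h_\tau\,,\quad
\tau^{-1}h_\theta\,,\quad\int PK_h''\,dx\,,\quad\int SK_h''\,dx\,.$$

Next we bound the nonlinear terms. By \eqref{eq:moser1}, a product $Z$ of two
such functions of the same variables satisfies $\|Z\|_*\lesssim\mu\tau^{-1}X$ and
$\|Z\|_\infty\lesssim\mu^2\tau^{-2}$. In $N$ and $\cR$, such products are multiplied
by $\sin(\phi/2)$ or $\sin(K_h+\lambda v)$. Each of these coefficients is a fixed
function of $x$ with bounded derivatives, plus a bounded function whose $H^8$
norm is $O(\|h\|_*+\|v\|_*)$. Hence
$$\|N\|_*+\|\cR\|_*\lesssim\mu\tau^{-1}X+\mu^2\tau^{-2}(\|h\|_*+\|v\|_*)
\lesssim\mu\tau^{-1}X\,.$$
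Since $\|\cR\|_\infty\lesssim\mu^2\tau^{-2}$, Claim~\ref{cl:average} and
\eqref{eq:admissible} also give $\|g_1\|_*+\|g_2\|_*\lesssim\mu\tau^{-1}X$.

Finally, the linear parts of \eqref{eq:Psi} and \eqref{eq:mod1} commute with
$\pd_x$ and $\pd_\theta$. Writing $(\cdot,\cdot)_*$ for the $H^8$ inner product,
we obtain
\begin{align*}
\frac12\frac{d}{d\tau}E^2={}&\Bigl(\Psi_\tau,\tau^{1/2}N-\frac{\Psi}{4\tau^2}\Bigr)_*
+\tau(p,g_1)_*+\tau(q,g_2)_*\\
&-\tau^{-3}\|\Psi_\theta\|_*^2-\frac12\bigl(\|p\|_*^2+\|q\|_*^2\bigr)\\
\le{}& CE\bigl(\tau^{-2}E+\mu\tau^{-1/2}X\bigr)\,.
\end{align*}
Moreover, $\|h(\tau)\|_*\le\|h(\tau_0)\|_*+C\int_{\tau_0}^\tau X(s)\,ds$. So
$Y=\tau^{1/2}X=E+\mu\tau^{-1/2}\|h\|_*$ satisfies
$$Y(\tau)\lesssim\eps+\int_{\tau_0}^\tau(s^{-2}+\mu s^{-1})Y(s)\,ds\,.$$
By Gronwall's inequality, $Y\lesssim\eps\tau^{C\mu}$. If $C\mu_0\le1/10$, then
$X\lesssim\eps\tau^{-2/5}$, and the lemma follows.
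\end{proof}

\section{Dispersive estimates for $w$}
\label{sec:dispersive}
We now freeze $\theta$ and regard \eqref{eq:Psi} as a free Klein-Gordon equation
on the line with source $F$.

\begin{lemma}\label{lem:decay}
We have
\begin{gather}
\label{eq:decay1}
|w|+|w_\tau|+\tau^{-1}|w_\theta|\lesssim(\eps+\mu^2)\tau^{-1}e^{-|\theta|/4}\,,\\
\label{eq:decay2}
|w_x|\lesssim(\eps+\mu^2)\la x\ra\tau^{-5/4}\,.
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:support}, we may assume $e^{|\theta|}\le\tau$. Lemma~\ref{lem:energy}
and the Sobolev embedding give $|w_\theta|\lesssim\eps\tau^{-2/5}\le\eps
e^{-|\theta|/4}$. They also give all the other bounds when $\tau\le\tau_0+1$.

We first prove that, uniformly in $\theta$,
\begin{equation}\label{eq:F}
\|F(\tau,\cdot,\theta)\|_{W^{2,1}(\R)}\lesssim(\eps+\mu^2)\tau^{-5/4}\,.
\end{equation}
Recall that $F$ is supported in $|x|\le\tau$. By the Schwarz inequality and the
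Sobolev embedding in $\theta$, the linear part of $F$ contributes at most
$$C\tau^{-2}\tau^{1/2}\|\Psi\|_*\lesssim\eps\tau^{-7/5}\,.$$
For $f=w$, $P$, $S$, we have $\|f\|_\infty\le\mu\tau^{-1}$ and
$\|\pd_x^6f\|_\infty\lesssim\|f\|_*\lesssim\mu\tau^{-2/5}$. The Landau-Kolmogorov
interpolation inequality yields
$$\|\pd_x^jf\|_\infty\lesssim\mu\tau^{-1+j/10}\quad\text{for $0\le j\le2$.}$$
Let $a=\sin(\phi/2)$ and $b=\cos(\phi/2)$. By \eqref{eq:B},
\begin{equation}\label{eq:sin}
|a|\lesssim\sech x+\tau^{-1}\,.
\end{equation}
By \eqref{eq:w}, $a_x=b(a+w/2)$ and $b_x=-a(a+w/2)$. It follows that
$|\pd_x^ja|\lesssim\sech x+\tau^{-1+j/10}$, and hence that
$\|\pd_x^ja\|_{L^1(|x|\le\tau)}\lesssim\tau^{j/10}$, for $0\le j\le2$. The Leibniz
rule now gives
$$\|\tau^{1/2}N\|_{W^{2,1}(\R)}\lesssim\mu^2\tau^{1/2-2+2/10}=\mu^2\tau^{-13/10}\,.$$
This proves \eqref{eq:F}.

Let $\chi(\tau)$ be smooth, with $\chi=0$ near $\tau_0$ and $\chi=1$ for
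$\tau\ge\tau_0+1$. Put $\widetilde F=\chi F+2\chi'\Psi_\tau+\chi''\Psi$. By
Lemma~\ref{lem:energy}, $\widetilde F$ also satisfies \eqref{eq:F}. Moreover,
$\widetilde F(s,x,\theta)=0$ unless $s\ge e^{|\theta|}$ and $|x|\le s$. For
$\tau\ge\tau_0+1$, Duhamel's formula gives
$$\Psi(\tau)=\int_{\tau_0}^\tau\frac{\sin((\tau-s)\la D\ra)}{\la D\ra}
\widetilde F(s)\,ds\,.$$
By \eqref{eq:disp1},
$$|\Psi|+|\Psi_\tau|\lesssim(\eps+\mu^2)\int_{e^{|\theta|}}^\tau
\la\tau-s\ra^{-1/2}s^{-5/4}ds\lesssim(\eps+\mu^2)\tau^{-1/2}e^{-|\theta|/4}\,,$$
which proves \eqref{eq:decay1}. To estimate $\Psi_x$, we use \eqref{eq:disp2} for
$s\le\tau/2$, where $\|x\widetilde F\|_{W^{2,1}}\lesssim s\|\widetilde F\|_{W^{2,1}}$,
and \eqref{eq:disp1} for $s\ge\tau/2$. We obtain
\begin{align*}
|\Psi_x|&\lesssim(\eps+\mu^2)\Bigl(\la x\ra\tau^{-3/2}\int_0^{\tau/2}s^{-1/4}ds
+\tau^{-5/4}\int_{\tau/2}^\tau\la\tau-s\ra^{-1/2}ds\Bigr)\\
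&\lesssim(\eps+\mu^2)\la x\ra\tau^{-3/4}\,.
\end{align*}
This is \eqref{eq:decay2}.
\end{proof}

\section{A priori estimates for $h(t,y)$}
\label{sec:crest}
In this section we show that the crest stays close to the free wave $h^0$.

\begin{lemma}\label{lem:crest}
In the region $\ell_+,\ell_-\ge0$,
$$|h-h^0|\lesssim\mu^2\,,\qquad
|\pd_{\ell_\pm}(h-h^0)|\lesssim\mu^2e^{-\ell_\pm/8}\,.$$
\end{lemma}

The bound $G=O(\mu^2\tau^{-2})$, which is immediate from \eqref{eq:B}, is not
enough for this. We need the following cancellation.

\begin{claim}\label{cl:force}
$|G|\lesssim\mu^2\tau^{-9/4}$.
\end{claim}
\begin{proof}
By \eqref{eq:sup}, the second term of $G$ is $O(\mu^3\tau^{-3})$. To treat the
first, fix $(\tau,\theta)$ and put
$$z=x-h\,,\qquad w_*=w(\tau,0,\theta)\,,\qquad f=v-w_*\tanh z\,.$$
By \eqref{eq:w}, $(\pd_z+\tanh z)v=w+O(v^2)$. Since $A\tanh x=1$, we deduce from
\eqref{eq:decay2} and \eqref{eq:B} that
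$$(\pd_z+\tanh z)f=w-w_*+O(v^2)=O(\mu\la z\ra^2\tau^{-5/4})\,.$$
Also $\int fK'(z)\,dz=0$, by \eqref{eq:orth} and because $K'(z)\tanh z$ is odd.
Hence \eqref{eq:inv1} with $k=2$ gives $|f|\lesssim\mu\la z\ra^2\tau^{-5/4}$, and so
$$v^2=w_*^2\tanh^2z+f(v+w_*\tanh z)=w_*^2\tanh^2z+O(\mu^2\la z\ra^2\tau^{-9/4})\,.$$
Now $\cR=-\frac12K''(z)v^2+O(|v|^3)$, and $K'(z)K''(z)\tanh^2z$ is odd. Therefore
$\int\cR K_h'\,dx=O(\mu^2\tau^{-9/4})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crest}]
Let $\Lambda=M^2/64-1$. Noting that $2\pd_{\ell_\pm}=\pd_\sigma\pm\pd_\theta$, we
define
$$r_\pm=2\pd_{\ell_\pm}(h-h^0)+\Lambda h_\sigma\,.$$
By \eqref{eq:mod2} and $\Box_0h^0=0$,
\begin{equation}\label{eq:transport}
2\pd_{\ell_\mp}r_\pm=\frac{\tau^2MG}{64}+\pd_\theta(\Lambda h_\theta)
\mp\pd_\theta(\Lambda h_\sigma)\,.
\end{equation}
From \eqref{eq:sup}, Lemma~\ref{lem:energy} and the Sobolev embedding, we have
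\begin{gather*}
|\Lambda|\lesssim\mu\tau^{-1}\,,\qquad|h_\sigma|+|h_\theta|\lesssim\mu\,,\\
|\Lambda_\theta|\lesssim\eps\tau^{-2/5}\,,\qquad
|h_{\sigma\theta}|+|h_{\theta\theta}|\lesssim\eps\tau^{3/5}\,.
\end{gather*}
So the last two terms in \eqref{eq:transport} are $O(\mu^2\tau^{-2/5})$. With
Claim~\ref{cl:force}, this gives
$$|\pd_{\ell_\mp}r_\pm|\lesssim\mu^2\tau^{-1/4}=\mu^2e^{-(\ell_++\ell_-)/8}\,.$$

We integrate $r_+$ backward along a line $\ell_+=\text{const}$. If
$\ell_+\ge2\log\tau_0$, the line reaches $\ell_-=0$ within the region
$\tau\ge\tau_0$, and $r_+=0$ there. Otherwise it reaches $\tau=\tau_0$, where
$r_+=O(\eps^2)$ by Lemma~\ref{lem:initial}, and in this case $\ell_+$ is bounded.
In both cases $|r_+|\lesssim\mu^2e^{-\ell_+/8}$. The same argument gives
$|r_-|\lesssim\mu^2e^{-\ell_-/8}$. Since
$|\Lambda h_\sigma|\lesssim\mu^2e^{-(\ell_++\ell_-)/2}$, the derivative bounds follow.

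Finally, we integrate $\pd_{\ell_+}(h-h^0)$ backward along $\ell_-=\text{const}$
until we meet $\ell_+=0$ or $\tau=\tau_0$. There $h-h^0$ is $0$ or $O(\eps^2)$.
Hence $|h-h^0|\lesssim\mu^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:stability}}
\label{sec:thm1}
Assume \eqref{eq:B}. By Lemma~\ref{lem:crest}, \eqref{eq:h0a} and \eqref{eq:pq},
$$|h|\lesssim\eps+\mu^2\,,\qquad
|p\pm q|=2M\tau^{-1}|\pd_{\ell_\pm}h|\lesssim(\eps+\mu^2)\tau^{-1}e^{-\ell_\pm/8}\,.$$
Inserting this and \eqref{eq:decay1} into Lemma~\ref{lem:recover}, we get
$$\bM(T)\le C_1(\eps+\mu^2)\,.$$
We may assume that $C_1\ge1$ and, by \eqref{eq:local}, that
$\bM(\tau_0)\le C_1\eps$. Take $\mu=4C_1\eps$. If $\eps$ is small, then
$\mu\le\mu_0$, and $\bM(T)\le\mu$ implies $\bM(T)\le\mu/2$. It also implies
$\|u\|_\infty\le3\mu$, so that $h$ is defined beyond $\tau=T$. Since $\bM(T)$ is
continuous in $T$, we conclude that \eqref{eq:B} holds for every $T$.

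We have thus shown that
\begin{gather}
\label{eq:final1}
|v|+|w|\lesssim\eps\tau^{-1}e^{-|\theta|/4}\,,\qquad
|P\pm S|\lesssim\eps\tau^{-1}\bigl(e^{-|\theta|/4}+e^{-\ell_\pm/8}\bigr)\,,\\
\label{eq:final2}
|h|\lesssim\eps\,,\qquad|h-h^0|\lesssim\eps^2\,,\qquad
|\pd_{\ell_\pm}h|\lesssim\eps e^{-\ell_\pm/8}
\end{gather}
for $\tau\ge\tau_0$. By \eqref{eq:local} and Lemma~\ref{lem:initial}, these bounds
hold in the whole region $\Omega=\{t\ge t_0\,,\ |y|\le t-1\}$. The translation of
time by $R+1$ affects only the constants in the theorem.

Since $\tau^2=(t+|y|)(t-|y|)$ and $e^{-|\theta|}=\tau/(t+|y|)$, we have
$$\tau^{-1}e^{-|\theta|/4}=(t+|y|)^{-5/8}(t-|y|)^{-3/8}\,.$$
This proves the first estimate in \eqref{T1}. For $|x|\ge\tau$ we have
$|v|=|K-K_h|\lesssim\eps e^{-|x|}$. Hence $\int v^2dx\lesssim\eps^2\tau^{-1}$, and
the second estimate follows from $\int_{-t}^t\tau^{-1}dy=\pi$.

For $|y|\le t/2$, the variable $\theta$ is bounded and $\tau\simeq t$. So
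\eqref{T2} follows from \eqref{eq:final1} and the relations
$$v_x=w+O(v)\,,\quad\phi_t=P\cosh\theta-S\sinh\theta\,,\quad
\phi_y=S\cosh\theta-P\sinh\theta\,.$$

The region $\Omega$ is preserved when $\ell_+$ or $\ell_-$ is increased. By
\eqref{eq:final2}, increasing $\ell_\pm$ changes $h$ by
$O(\eps e^{-\ell_\pm/8})$. Therefore $h$ has a limit $h_\infty$ as
$\min(\ell_+,\ell_-)\to\infty$, and
\begin{equation}\label{eq:hlimit}
|h-h_\infty|\lesssim\eps\bigl(e^{-\ell_+/8}+e^{-\ell_-/8}\bigr)
\lesssim\eps(t-|y|)^{-1/8}\quad\text{in $\Omega$.}
\end{equation}
This is \eqref{T3}. Finally, \eqref{T4} follows from \eqref{eq:h0b} and
$|h-h^0|\lesssim\eps^2$. \qed

\section{Proof of Theorem~\ref{thm:instability}}
\label{sec:thm2}
We have $\phi-K=\eta+v$, and $\|v(t)\|_{L^2}$ is bounded by \eqref{T1}. With the
substitution $y=t\xi$,
$$t^{-1}\|\eta(t)\|_{L^2(\R^2)}^2
=\int_{-1}^1\|K(\cdot-h(t,t\xi))-K\|_{L^2(\R)}^2\,d\xi\,.$$
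The integrand is bounded, and $h(t,t\xi)\to h_\infty$ for $|\xi|<1$ by
\eqref{eq:hlimit}. Dominated convergence gives the stated limit. For the data
$(K,\lambda u_1)$, \eqref{T4} shows that
$$h_\infty=-\frac\lambda8\int_{\R^2}u_1\sech x\,dxdy+O(\lambda^2)\,,$$
with a constant depending on $u_1$. This is nonzero for small $\lambda\ne0$. \qed

\section{Proof of Theorem~\ref{thm:scattering}}
\label{sec:thm3}
Let $f_+(s)$ be the limit of $h(t,t-s)$ as $t\to\infty$, and let $f_-(s)$ be the
limit of $h(t,s-t)$. They exist by \eqref{eq:final2}, and they vanish for $s\le1$,
which is $s\le-R$ in the original time. By \eqref{eq:hlimit},
$|f_\pm(s)-h_\infty|\lesssim\eps s^{-1/8}$ for $s\ge1$. If $y\ge0$, then
\eqref{eq:final2} gives
$$|h(t,y)-f_+(t-y)|+|f_-(t+y)-h_\infty|\lesssim\eps(t+y)^{-1/8}\le\eps t^{-1/8}\,.$$
The case $y\le0$ is symmetric. This proves the assertion on $h$.

In $\Omega$ we have $\max(\ell_+,\ell_-)=\sigma+|\theta|\ge2|\theta|$. By
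\eqref{eq:final1}, both $P+S$ and $P-S$ are $O(\eps\tau^{-1})$, and at least one of
them is $O(\eps\tau^{-1}e^{-|\theta|/4})$. Since $Q(\phi,\phi)=(P+S)(P-S)$, it
follows from \eqref{eq:sin} that
$$|N|\lesssim\eps^2(\sech x+\tau^{-1})\tau^{-2}e^{-|\theta|/4}\,.$$
Recall that $N=0$ for $|x|\ge\tau$. Using $e^{-|\theta|}\le\tau/t$ and
$\tau^2\ge t(t-|y|)$, we obtain
$$\|N(t)\|_{L^2(\R^2)}^2\lesssim\eps^4\int_{|y|\le t-1}\tau^{-4}e^{-|\theta|/2}dy
\lesssim\eps^4t^{-9/4}\int_1^\infty s^{-7/4}ds\,.$$
Thus $\|N(t)\|_{L^2}\lesssim\eps^2t^{-9/8}$, which is integrable. With
$\omega=(1-\pd_x^2-\pd_y^2)^{1/2}$, define
$$w_\infty(t)=w(t)+\int_t^\infty\omega^{-1}\sin((t-s)\omega)N(s)\,ds\,.$$
By \eqref{eq:KG}, $w_\infty$ solves the free equation, and
$$\|(w-w_\infty)(t)\|_{H^1}+\|\pd_t(w-w_\infty)(t)\|_{L^2}
\lesssim\int_t^\infty\|N(s)\|_{L^2}\,ds\lesssim\eps^2t^{-1/8}\,.\qed$$

\begin{thebibliography}{99}
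\bibitem{AMP} M.~A.~Alejo, C.~Mu\~noz and J.~M.~Palacios,
{\it On asymptotic stability of the sine-Gordon kink in the energy space},
Comm. Math. Phys. \textbf{402} (2023), 581--636.
\bibitem{Bog} E.~B.~Bogomol'nyi,
{\it The stability of classical solutions},
Sov. J. Nucl. Phys. \textbf{24} (1976), 449--454.
\bibitem{CLL} G.~Chen, J.~Liu and B.~Lu,
{\it Long-time asymptotics and stability for the sine-Gordon equation},
arXiv:2009.04260.
\bibitem{CL} G.~Chen and J.~L\"uhrmann,
{\it Asymptotic stability of the sine-Gordon kink}, preprint, 2024.
\bibitem{Cu} S.~Cuccagna,
{\it On asymptotic stability in 3D of kinks for the $\phi^4$ model},
Trans. Amer. Math. Soc. \textbf{360} (2008), 2581--2614.
\bibitem{Del} J.-M.~Delort,
{\it Existence globale et comportement asymptotique pour l'\'equation de
Klein-Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1},
Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 1--61.
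\bibitem{GKT} S.~Gustafson, K.~Kang and T.-P.~Tsai,
{\it Asymptotic stability of harmonic maps under the Schr\"odinger flow},
Duke Math. J. \textbf{145} (2008), 537--583.
\bibitem{HPW} D.~B.~Henry, J.~F.~Perez and W.~F.~Wreszinski,
{\it Stability theory for solitary-wave solutions of scalar field equations},
Comm. Math. Phys. \textbf{85} (1982), 351--361.
\bibitem{Jer} R.~Jerrard,
{\it Defects in semilinear wave equations and timelike minimal surfaces in
Minkowski space}, Anal. PDE \textbf{4} (2011), 285--340.
\bibitem{Kap} T.~Kapitula,
{\it Multidimensional stability of planar traveling waves},
Trans. Amer. Math. Soc. \textbf{349} (1997), 257--269.
\bibitem{Kla} S.~Klainerman,
{\it Global existence of small amplitude solutions to nonlinear Klein-Gordon
equations in four space-time dimensions},
Comm. Pure Appl. Math. \textbf{38} (1985), 631--641.
\bibitem{KY} H.~Koch and D.~Yu,
{\it Asymptotic stability of the sine-Gordon kinks under perturbations in
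weighted Sobolev norms}, preprint, 2023.
\bibitem{KMMV} M.~Kowalczyk, Y.~Martel, C.~Mu\~noz and H.~Van Den Bosch,
{\it A sufficient condition for asymptotic stability of kinks in general
$(1+1)$-scalar field models}, Ann. PDE \textbf{7} (2021), Paper No.~10.
\bibitem{LS} J.~L\"uhrmann and W.~Schlag,
{\it Asymptotic stability of the sine-Gordon kink under odd perturbations},
Duke Math. J. \textbf{172} (2023), 2715--2820.
\bibitem{Miz} T.~Mizumachi,
{\it Stability of line solitons for the KP-II equation in $\R^2$},
Mem. Amer. Math. Soc. \textbf{238} (2015), no.~1125; arXiv:1303.3532.
\bibitem{Miz2} T.~Mizumachi,
{\it Stability of line solitons for the KP-II equation in $\R^2$, II},
arXiv:1512.08334.
\bibitem{MT} T.~Mizumachi and N.~Tzvetkov,
{\it Stability of the line soliton of the KP-II equation under periodic
transverse perturbations}, Math. Ann. \textbf{352} (2012), 659--690.
\bibitem{Pom} L.~Pompili,
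{\it On the B\"acklund transform and the stability of the line soliton of the
KP-II equation on $\R^2$}, arXiv:2412.12530.
\bibitem{RS} I.~Rodnianski and J.~Sterbenz,
{\it On the formation of singularities in the critical $O(3)$ $\sigma$-model},
Ann. of Math. \textbf{172} (2010), 187--242.
\bibitem{Tay} M.~E.~Taylor,
{\it Partial Differential Equations III. Nonlinear Equations},
Springer, New York, 1996.
\bibitem{VV} Vachaspati and T.~Vachaspati,
{\it Travelling waves on domain walls and cosmic strings},
Phys. Lett. B \textbf{238} (1990), 41--44.
\bibitem{Xin} J.~X.~Xin,
{\it Multidimensional stability of traveling waves in a bistable
reaction-diffusion equation, I},
Comm. Partial Differential Equations \textbf{17} (1992), 1889--1899.
\end{thebibliography}
\end{document}
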